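# The isoperimetric problem in $\widetilde{\mathrm{SL}}_2(\mathbb R)$ and in the Berger spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the isoperimetric problem, for all volumes, in the homogeneous 3-manifolds $\mathbb E(\kappa,\tau)$ in which it was open. For $\kappa\le 4\tau^2$, which includes $\widetilde{\mathrm{SL}}_2(\mathbb R)$, the solutions are exactly the rotational spheres of constant mean curvature. In the remaining Berger spheres every solution is a rotational sphere or a Hopf torus.

## 1. Introduction

The simply connected homogeneous space $\mathbb E=\mathbb E(\kappa,\tau)$ has a Riemannian fibration $\Pi:\mathbb E\to\mathbb M^2(\kappa)$ with bundle curvature $\tau$. We assume $\tau>0$. Then $\mathbb E$ is $\widetilde{\mathrm{SL}}_2(\mathbb R)$, the Heisenberg space $\mathrm{Nil}_3$, or a Berger sphere, according as $\kappa<0$, $\kappa=0$ or $\kappa>0$. Its volume $|\mathbb E|$ is $32\pi^2\tau/\kappa^2$ in the last case and infinite otherwise. Let $I(V)$ be the least boundary area of a region of volume $V$. A *minimizer* is a region attaining it.

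Käse [K] classified the screw motion invariant surfaces of constant mean curvature (CMC) $H>0$ with $4H^2+\kappa>0$. They include the rotational spheres $S_H$, unduloids, tubes and, for $\kappa>0$, the *Hopf tori*, by which we mean the preimages of round circles. A basic question behind such classifications is which CMC surfaces, invariant or not, bound minimizers; see the survey [D2].

**Previous results.** Besides the space forms, the problem was solved in $\mathbb H^2\times\mathbb R$ by Hsiang and Hsiang [HH] and in $\mathbb S^2\times\mathbb R$ by Pedrosa [Pe]. In $\mathrm{Sol}_3$ the solutions are among the CMC spheres classified in [DM, M]. These results rely on reflections, which do not exist when $\tau\neq0$ and $\kappa\ne4\tau^2$. There the problem had been solved in two cases:

- the Berger spheres with $\frac13\le 4\tau^2/\kappa<1$, by Torralbo and Urbano [TU];
- $\mathrm{Nil}_3$, in November 2026, by Espinar and Mira [EM], whose proof uses the Heisenberg dilations.

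In $\widetilde{\mathrm{SL}}_2(\mathbb R)$ the large-volume asymptotics were studied in [MMPR]. In Berger spheres with small $4\tau^2/\kappa$, Hopf tori beat spheres for some volumes [To], and Käse and Torralbo [KT] found numerically that tubes do not beat Hopf tori.

We settle all remaining cases.

**Theorem A.** *Let $\tau>0$.*

1. *If $\kappa\le4\tau^2$, the minimizers in $\mathbb E(\kappa,\tau)$ are exactly the compact regions bounded by rotational CMC spheres. For each volume the minimizer is unique up to isometry.*
2. *If $\kappa>4\tau^2$, every minimizer is bounded by a rotational CMC sphere or by a Hopf torus. Thus $I(V)$ is the least of $\sqrt{\kappa V(|\mathbb E|-V)}$ and the areas of the embedded spheres $S_H$ that bound volume $V$.*

The theorem is new for all $\kappa<0$, and for all Berger spheres with $4\tau^2/\kappa\notin[\frac13,1]$. To my knowledge $\widetilde{\mathrm{SL}}_2(\mathbb R)$ was the last Thurston geometry whose isoperimetric surfaces had not been identified. For $\kappa=0$ we obtain a proof without dilations of the isoperimetric theorem of [EM].

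Part 2 rests on the following result.

**Theorem B.** *If $\kappa>4\tau^2>0$, every immersed CMC torus in $\mathbb E(\kappa,\tau)$ whose Jacobi operator has index one covers a Hopf torus.*

Part 1 also gives the sharp sub-Riemannian isoperimetric inequality in $\mathbb S^3$ and $\widetilde{\mathrm{SL}}_2(\mathbb R)$ (Corollary C, §7).

**Method.** For $\kappa<4\tau^2$ we do not show that surfaces of positive genus are unstable. We show that a minimizer of positive genus makes $I$ more concave than the profile of the spheres, by a definite factor, and that this defect persists for all larger volumes. This contradicts the growth of $I$ when $\kappa\le0$, and the value of $|\mathbb E|$ when $\kappa>0$. For Theorem B, the Killing fields define a harmonic map from the torus to $\mathbb S^3$, and we show that it has more infinitesimal deformations than index one permits.

## 2. Preliminaries

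### Surfaces

Let $\xi$ be the unit vertical Killing field, so that $\bar\nabla_v\xi=\tau\, v\times\xi$. Let $\Sigma$ be a closed connected CMC surface of genus $g$ and area $A$, with unit normal $N$. The normal points outward when $\Sigma$ bounds a given region. Put $S=\bar\nabla N$, $2H=\operatorname{tr}S$, and
$$a=4H^2+\kappa,\qquad b=4\tau^2-\kappa,\qquad \nu=\langle N,\xi\rangle .$$
The Gauss equation is $K=\det S+\tau^2-b\nu^2$, and $\operatorname{Ric}(N)=\kappa-2\tau^2+b\nu^2$; see [D1]. The Jacobi operator and its quadratic form are
$$L=\Delta+q,\qquad q=|S|^2+\operatorname{Ric}(N)=a-b\nu^2-2K,\qquad Q(u)=\int_\Sigma |\nabla u|^2-qu^2 .$$
Normal components of Killing fields, such as $\nu$, lie in $\ker L$. By Gauss–Bonnet,
$$\int_\Sigma q=\int_\Sigma(a-b\nu^2)+8\pi(g-1).\tag{1}$$

### Spheres

By Abresch and Rosenberg [AR], every immersed CMC sphere is congruent to a rotational sphere $S_H$. For $H>0$ and $a>0$ this is the surface of zero pitch and zero energy in [K]. With $t=H^{-1}\sin\sigma$, its area is
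$$\mathcal A(H)=\frac{2\pi}{H}\int_0^\pi\frac{t\sqrt{1+\tau^2t^2}}{(1+\kappa t^2/4)^2}\,d\sigma
=16\pi(a+b)\int_0^1\frac{d\nu}{(a+b\nu^2)^2}=\frac{8\pi F}{a}.\tag{2}$$
Here we substituted $\nu=\cos\sigma/\sqrt{1+\tau^2t^2}$, and with $X=\sqrt{|b|/a}$,
$$F=1+\frac{1+X^2}{X}\arctan X\quad(b>0),\qquad F=1+\frac{1-X^2}{X}\operatorname{artanh}X\quad(b<0).$$

Define $\mathcal V(H)=-\int_H^\infty \mathcal A'(h)\,\frac{dh}{2h}$. With $D=a+b\nu^2$ we have
$$-\frac{\mathcal A'}{2H}=64\pi\int_0^1\big(D^{-2}+2b(1-\nu^2)D^{-3}\big)\,d\nu .$$
For $\kappa>0$, integrating first in $H$ gives
$$\mathcal V(0)=4\pi^2\int_0^1\Big(\frac{12\tau^2}{(\kappa+b\nu^2)^{5/2}}-\frac1{(\kappa+b\nu^2)^{3/2}}\Big)d\nu=\frac{16\pi^2\tau}{\kappa^2}=\frac{|\mathbb E|}2.\tag{3}$$

### The profile

We use the following standard facts about homogeneous 3-manifolds; see [Ro, MMPR]. Minimizers exist for all volumes and are bounded. Their boundaries are smooth embedded CMC surfaces, with $Q(u)\ge0$ whenever $\int u=0$. The function $I$ is continuous and positive, and $I(V)=O(V^{2/3})$ as $V\to0$. For $\kappa>0$ it is symmetric about $|\mathbb E|/2$.

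Each boundary component of a minimizer bounds a compact region, since $\mathbb E$ is diffeomorphic to $\mathbb R^3$ or $\mathbb S^3$. So the normal component of any Killing field has zero mean on it. Hence $\ker L$ contains a function that changes sign, and the first eigenfunction of that component has $Q<0$. It follows that *the boundary of a minimizer is connected and has index one*.

Vary a minimizer of volume $V$ with a normal speed $u$ such that $\int u\neq0$. Expressing area in terms of volume gives, as in [BP], a smooth function $f\ge I$ near $V$ with
$$f(V)=I(V),\qquad f'(V)=2H,\qquad f''(V)=Q(u)\Big/\Big(\int_\Sigma u\Big)^2.\tag{4}$$
Taking for $u$ the first eigenfunction shows that $I$ is strictly concave. Moreover $I'_+(V)\le2H\le I'_-(V)$, and $I''(V)\le f''(V)$ wherever $I$ is twice differentiable, which is almost everywhere.

## 3. Positive genus forces extra concavity

In this section $a,b>0$. Put $\Theta=\arctan X$ and $s=b/(a+b)=X^2/(1+X^2)$. Define $k=k(H)$ by
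$$k=-2a\,\frac{\partial\log\mathcal A}{\partial a}=3-\frac{2\Theta}{X+(1+X^2)\Theta},\qquad\text{so that}\qquad \frac{\mathcal A'(H)}{\mathcal A(H)}=-\frac{4Hk}{a}.\tag{5}$$
Since $X\ge\Theta$, we have $k\ge2$. Also $k\ge 3-2/(1+X^2)=1+2s$. Therefore
$$1+\tfrac{16}9s=\tfrac1{18}\cdot2+\tfrac89(1+2s)\le\tfrac{17}{18}\,k.\tag{6}$$

Along the family of spheres, $d^2\mathcal A/d\mathcal V^2=-a/(k\mathcal A)$. Positive genus gives a strictly stronger bound.

**Proposition 1.** *If $g\ge1$, then $u=\sqrt{1+X^2\nu^2}$ satisfies*
$$\frac{Q(u)}{(\int u)^2}\le-\frac{18}{17}\,\frac{a}{kA}.$$

The identity (7) below extends a formula of [EM] for $\mathrm{Nil}_3$, and the Cauchy–Schwarz argument in Step 3 has a close analogue there.

*Proof.* **Step 1: an integral identity.** Let $T=\xi-\nu N$, $J=N\times{}$, $P=S+\tau J$ and $\delta=\det P$. Differentiating $\xi=T+\nu N$ gives $\nabla T=-\nu P$ and $\nabla\nu=P^*T$. The Gauss equation gives $q=a+b\nu^2-2\delta$. The field $U=2HT-2\tau JT$ satisfies
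$$|U|^2=(a+b)(1-\nu^2),\qquad \operatorname{div}U=-(a+b)\nu .$$
By Cayley–Hamilton, $PP^*=2HP^*-\delta+2\tau JP^*$. Hence $|\nabla\nu|^2=\langle\nabla\nu,U\rangle-(1-\nu^2)\delta$. Using $\Delta\nu=-q\nu$, we obtain for $M(\nu)=(1-\nu^2)\psi(\nu)$
$$\operatorname{div}\big(\psi(\nu)(\nabla\nu-U)\big)=-M'(\nu)\,\delta+b\nu M(\nu).$$
So $\int qM'=\int\big((a+b\nu^2)M'-2b\nu M\big)$ whenever $M(\pm1)=0$. The case $M=\nu$ is covered by (1). Now pass to the variable $x=X\nu$. For every smooth odd function $M(x)$ we get
$$\int_\Sigma qM'(x)=a\int_\Sigma\big((1+x^2)M'(x)-2xM(x)\big)+8\pi(g-1)\frac{M(X)}X.\tag{7}$$

**Step 2: two energies.** Put
$$\theta=\arctan x,\qquad \zeta=\frac1A\int_\Sigma x\theta\ \ge0,\qquad G=\frac{4\pi(g-1)F}{aA}\ \ge0 .$$
Since $Lx=0$, we have $\int h'(x)|\nabla x|^2=\int qxh(x)$ for every smooth $h$.

Taking $h=x-\theta$ gives $-Q(u)=\int q(1+x\theta)$. Then (7) with $M=\frac12\big(x+(1+x^2)\theta\big)$ yields
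$$-Q(u)=aA(1+G).\tag{8}$$
Next take $h=\frac12\big(\theta+\frac{x}{1+x^2}\big)$ and $M=\frac14\big(x+(x^2-1)\theta\big)$. Then $M'=xh$ and $M(X)/X\le F/4$, so
$$\int_\Sigma|\nabla\theta|^2\le aA\,(\zeta+G/2).\tag{9}$$

**Step 3: the mean of $u$.** We have $\int\langle\nabla\theta,U\rangle=(a+b)A\zeta/X$ and $|U|^2\le a+b$. Cauchy–Schwarz and (9) give
$$\zeta^2\le s(\zeta+G/2).$$
Hence $\zeta\le s+G/2$, and then $\zeta^2\le s(1+G)$. Since $u-1=x\tan(\theta/2)\le\frac2\pi x\theta\le\frac23x\theta$,
$$\Big(\frac1A\int_\Sigma u\Big)^2\le1+\tfrac43\zeta+\tfrac49\zeta^2\le\big(1+\tfrac{16}9s\big)(1+G).$$
Combine this with (6) and (8). ∎

## 4. Proof of Theorem A(1)

The case $b=0$ is the round sphere, so let $b>0$. On $(0,|\mathbb E|/2)$ put $H(V)=I'_+(V)/2$.

Then $H(V)>0$ and $a=4H(V)^2+\kappa>0$. For $\kappa>0$ this follows from strict concavity and symmetry. For $\kappa\le0$, comparison with the smallest enclosing vertical cylinder shows that every minimizer has $2H>\sqrt{-\kappa}$, and the claim follows because $I'$ is monotone.

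Define
$$\Lambda(V)=\log\frac{I(V)}{\mathcal A(H(V))}.$$
This is the sum of a locally Lipschitz function and a nonincreasing function. So its increments are bounded above by the integral of its almost-everywhere derivative, which by (5) is
$$\Lambda'=\frac{I'}{I}\Big(1+\frac{k\,I\,I''}{a}\Big).\tag{10}$$
If $I$ is twice differentiable at $V$ and $\Lambda(V)\ne0$, then by (2) no minimizer of volume $V$ is bounded by a sphere. Proposition 1 and (4) give
$$\Lambda'\le-\tfrac1{17}\,I'/I\qquad\text{a.e. on }\{\Lambda\neq0\}.\tag{11}$$
On $\{\Lambda=0\}$ we have $\Lambda'=0$ almost everywhere. Thus $\Lambda$ is nonincreasing. We claim that $\Lambda\equiv0$.

**First, $\Lambda\le0$.** Concavity gives $I'\le I/V$, so $8\pi e^\Lambda\le(I^2/V^2+|\kappa|)I$ stays bounded as $V\to0$. If $\Lambda(V_0)>0$, then (11) holds on $(0,V_0)$. This forces $\Lambda\to+\infty$ as $V\to0$, a contradiction.

**The case $\kappa>0$.** We compare volumes, in the spirit of Bray [Br]. By (10), $I''\le-a/(kI)$ almost everywhere. So the nondecreasing function $\mathcal V(H(V))$ has derivative $-k\mathcal A I''/a\ge e^{-\Lambda}$. By (3),
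$$\frac{|\mathbb E|}2=\mathcal V(0)\ge\int_0^{|\mathbb E|/2}e^{-\Lambda}\,dV .$$
As $\Lambda$ is monotone and nonpositive, $\Lambda\equiv0$.

**The case $\kappa\le0$.** Suppose $\Lambda(V_0)<0$. Then (11) holds on $(V_0,\infty)$, and there $I^{18/17}\le C\mathcal A(H)\le C'a^{-3/2}$. Thus
$$(I')^2+\kappa\le C\,I^{-12/17}\qquad\text{a.e. on }(V_0,\infty).\tag{12}$$

If $\kappa=0$, this gives $I=O(V^{17/23})$. But area dominates horizontal perimeter, so Pansu's inequality [Pa] gives $I\ge cV^{3/4}$. Since $17/23<3/4$, this is a contradiction.

If $\kappa<0$, then $I\ge\sqrt{|\kappa|}\,V$, and (12) gives $I\le\sqrt{|\kappa|}\,V+O(V^{5/17})$. Since $5/17<1/3$, this contradicts the inequality
$$I(V)^2\ge|\kappa|V^2+cV^{4/3}.\tag{13}$$

To prove (13), let $\Omega$ be a minimizer. Let $\ell(p)$ be the length of $\Omega\cap\Pi^{-1}(p)$, let $\alpha(t)$ be the area of $\{\ell>t\}$, and put $\alpha_0=\alpha(0)$. The Jacobian of $\Pi|_\Sigma$ is $|\nu|$, so $\int|\nu|\ge2\alpha_0$. The divergence theorem, applied to horizontal lifts of vector fields, shows that $\int\sqrt{1-\nu^2}$ is at least the total variation of $\ell$. The coarea formula and the isoperimetric inequality of $\mathbb M^2(\kappa)$ then give
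$$\int_\Sigma\sqrt{1-\nu^2}\ge\int_0^\infty\sqrt{4\pi\alpha+|\kappa|\alpha^2}\,dt\ge V\sqrt{|\kappa|+4\pi/\alpha_0}.$$
Therefore
$$A^2\ge\Big(\int|\nu|\Big)^2+\Big(\int\sqrt{1-\nu^2}\Big)^2\ge|\kappa|V^2+4\alpha_0^2+\frac{4\pi V^2}{\alpha_0}.$$
Minimizing over $\alpha_0$ gives (13).

**Conclusion.** We have $I=\mathcal A(I'_+/2)$ on $(0,|\mathbb E|/2)$. So $I$ is smooth there, $I''=-a/(kI)$, and $H(V)\to\infty$ as $V\to0$. It follows that $\mathcal V(H(V))=V$. If $\kappa>0$, then $H(V)\to0$ as $V\to|\mathbb E|/2$ by (3). By symmetry, $I$ is then $C^2$ and satisfies the same equation on $(0,|\mathbb E|)$.

A minimizer of positive genus, at any volume, would give $I''\le-\frac{18}{17}a/(kI)$ at that volume. So every minimizer is bounded by a sphere, whose mean curvature $I'(V)/2$ is determined by $V$. Since $\mathcal V$ is injective, every $S_H$ occurs. At half volume in a Berger sphere, $S_0$ is a great sphere and its two sides are congruent. ∎

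## 5. Proof of Theorem B

Let $b<0$ and let $\Sigma$ be a CMC torus of index one. It suffices to show $\nu\equiv0$, for then $\Sigma$ lies over a curve of constant geodesic curvature.

### 5.1. The harmonic map

For functions $u,v$ put $W(u,v)=*(u\,dv-v\,du)$, where $*dx=dy$ and $*dy=-dx$. This form is conformally invariant, and it is closed when $u,v\in\mathcal K:=\ker L$.

Suppose $u,v$ are the normal components of commuting Killing fields $E_1,E_2$. From $\nabla u=SE_1^\top-(\bar\nabla_NE_1)^\top$ and $[E_1,E_2]=0$ we get $u\nabla v-v\nabla u=[E_1^\top,E_2^\top]$. Contract this with the area form, and use Cartan's formula with $\operatorname{div}E_1^\top=-2Hu$ and $\operatorname{div}E_2^\top=-2Hv$. The result is
$$W(u,v)=-d\langle N,E_1\times E_2\rangle+2H\langle E_1\times E_2,\cdot\,\rangle.\tag{14}$$

Let $f_1,f_2,f_3$ be the coordinates of $\mathbb S^2(\kappa)\subset\mathbb R^3$, pulled back to $\mathbb E$. Then $\sum f_j^2=1/\kappa$, and $\sum df_j^2$ is the horizontal part of the metric. The fields $\xi\times\bar\nabla f_j-2\tau f_j\xi$ are Killing and commute with $\xi$. Let $\phi_1,\phi_2,\phi_3$ be their normal components, and put
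$$\phi_4=n=\sqrt{1-4\tau^2/\kappa}\;\nu .$$
Then $|\phi|=1$ and $L\phi=0$, so $\phi:\Sigma\to\mathbb S^3$ is harmonic. By (14), for $j\le3$,
$$W(\nu,\phi_j)=d\big(N(f_j)-2Hf_j\big),\qquad\text{and}\qquad \sum_{j\le3}\phi_j\big(N(f_j)-2Hf_j\big)=\frac{4H\tau}{\kappa}\nu.\tag{15}$$

From now on we use a flat conformal metric $|dz|^2$, with $z=x+iy$, and rescale $q$ accordingly. Then $q=|\nabla\phi|^2$, and $q>0$ because $\operatorname{Ric}>0$. The function $\phi_z\cdot\phi_z$ is holomorphic, hence constant.

For $u,v\in\mathcal K$ write $u\sim v$ if $W(u,v)$ is exact. This is equivalent to $\int uv_x=\int uv_y=0$. Let
$$\mathcal K_0=\{w\in\mathcal K:\ w\sim\phi_j\text{ for }j=1,\dots,4\}.$$
For $w\in\mathcal K_0$ choose $\rho_w:\Sigma\to\mathbb R^4$ with $d\rho_w=W(w,\phi)$, and put $r_w=\phi\cdot\rho_w$. By (15), with a suitable choice of the constant fourth component of $\rho_n$,
$$n\in\mathcal K_0,\qquad r_n=0.\tag{16}$$

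### 5.2. Linearly dependent components

Suppose $\phi$ takes values in a great 2-sphere. We follow Ritoré and Ros [RR]. If $\phi_z\cdot\phi_z=0$, then $\phi$ is a branched covering, and $q$ vanishes at a branch point. This is impossible. So, after rotating and scaling $z$,
$$\phi_x=\cosh\omega\;e,\qquad \phi_y=\sinh\omega\;\phi\times e,\qquad |e|=1 .$$
The structure equations give $q=\cosh2\omega$ and $\Delta\omega+\sinh\omega\cosh\omega=0$. Hence
$$L\sinh\omega=(|\nabla\omega|^2+\sinh^2\omega)\sinh\omega .$$
If $\omega\not\equiv0$, it changes sign, since $\int\sinh2\omega=0$. The positive and negative parts of $\sinh\omega$ then give index at least two. So $\omega\equiv0$, and the $\phi_j$ span $\langle\cos x,\sin x\rangle$. By (16), $n\sim n_x$, which means $\int n_x^2=0$. Thus $n\equiv0$, as required.

It remains to reach a contradiction when **the $\phi_j$ are linearly independent**, which we now assume.

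### 5.3. Consequences of index one

Call $Y:\Sigma\to\mathbb R^4$ *tangent* if $\phi\cdot Y=0$. Let $\mathcal D$ be the space of functions $p$ such that $LY=-p\phi$ for some tangent $Y$. Taking $Y=\phi_x$ and $Y=\phi_y$ shows that $q_x,q_y\in\mathcal D$.

The next lemma compares the second variation of the energy with $Q$, as in [ES, Kar].

**Lemma 2.** $\dim\mathcal D\le2$.

*Proof.* Since $Q(1)<0$ and the index is one, $\int qu=0$ implies $Q(u)\ge0$, with equality only for $u\in\mathcal K$. Extend $Q$ to $\mathbb R^4$-valued maps by summing over components.

For $c\in\mathbb R^4$ let $c^\top=c-(c\cdot\phi)\phi$. Using $\int|\nabla(c\cdot\phi)|^2=\int q(c\cdot\phi)^2$, we find
$$Q(c^\top)=3\int q\,(c\cdot\phi)^2-|c|^2\int q .$$
The form $c\mapsto\int q(c\cdot\phi)^2/\int q$ is positive definite with trace one. Its two smallest eigenvalues are therefore less than $1/3$. So $Q(c^\top)$ is negative definite on some 2-plane.

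Suppose $p_1,p_2,p_3\in\mathcal D$ are independent, with tangent fields $Y_1,Y_2,Y_3$. Each $Y_i$ is $Q$-orthogonal to every tangent field. Consider $Z=c^\top+\sum t_iY_i$ with $c$ in the 2-plane. There are five parameters, so some nonzero $(c,t)$ satisfies the four conditions $\int qZ=0$. Then $0\le Q(Z)=Q(c^\top)$. Hence $c=0$ and $LZ=0$, that is, $\sum t_ip_i=0$. This is a contradiction. ∎

**Lemma 3.** *If $Y$ is tangent, $LY=0$ and $\phi_z\cdot Y_z=0$, then $Y=C\phi$ for a constant skew matrix $C$.*

*Proof.* Fix $z_0$ and let $h=\phi\cdot Y(z_0)+Y\cdot\phi(z_0)\in\mathcal K$. Differentiating $\phi\cdot Y=0$ and $\phi_z\cdot Y_z=0$ gives $\partial_z^mh(z_0)=0$ for $0\le m\le3$. If $h\not\equiv0$, its leading Taylor term is a real harmonic polynomial, so $h$ vanishes to order at least four.

But $h$ is a first nonconstant eigenfunction of the metric $q|dz|^2$. On a torus such a function vanishes to order at most three, by Courant's theorem and Euler's formula [Ch]. So $h\equiv0$ for every $z_0$, that is,
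$$\sum_j(\phi_j\otimes Y_j+Y_j\otimes\phi_j)=0.$$
The claim follows from the independence of the $\phi_j$. ∎

**Lemma 4.** *The functions $q_x,q_y$ form a basis of $\mathcal D$.*

*Proof.* By Lemma 2 it suffices to prove independence. Otherwise we may rotate $z$ so that $q_y=0$. Lemma 3 then gives $\phi_y=C\phi$. Hence $n\sim n_y$, so $n_y=0$.

A skew matrix has even rank, so there is a combination $w$ of the $\phi_j$, independent of $n$, with $w_y=0$. The form $W(n,w)=(nw_x-wn_x)\,dy$ has constant coefficient and is exact, so it vanishes. Then $w$ is a multiple of $n$, a contradiction. ∎

**Lemma 5.** $\dim\mathcal K_0\ge2$.

*Proof.* The matrix of closed forms $W_{ij}=W(\phi_i,\phi_j)$ is cohomologous to $M_1dx+M_2dy$, with $M_1,M_2$ constant and skew. Since $\sum_jW_{ij}\wedge W_{jk}=-d\phi_i\wedge d\phi_k$ is exact, $[M_1,M_2]=0$. By (16) the fourth rows and columns vanish.

Commuting elements of $\mathfrak{so}(3)$ have a common kernel vector $c\neq0$. Then $\sum_{j\le3}c_j\phi_j$ lies in $\mathcal K_0$ and is independent of $n$. ∎

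### 5.4. Further deformations

We now use an infinitesimal form of the classical Moutard transformation. For $w\in\mathcal K_0$ we have $n\sim w$, so we may choose $\psi_w$ with $d\psi_w=W(n,w)$.

**Lemma 6.** *For each $w\in\mathcal K_0$ there is a unique constant vector field $\partial_w$ with $\partial_wq=2\Delta\psi_w$. Moreover,*
$$\partial_wu+\psi_wu\in\mathcal K_0\qquad\text{for }u=n\text{ and }u=w.\tag{17}$$

*Proof.* Write $\psi=\psi_w$ and $\{u,v\}=u_xv_y-u_yv_x$. If $d\rho=W(u,v)$, then for every function $h$
$$\Delta\rho=-2\{u,v\},\qquad\nabla h\cdot\nabla\rho=v\{h,u\}-u\{h,v\},\qquad\rho_z=-i(uv_z-vu_z).$$
Put $Z=n\rho_w-w\rho_n$. The first two formulas give
$$LZ=4\{n,w\}\phi=-2(\Delta\psi)\phi,\qquad Lr_w=0,\qquad L(\psi u)=2(\Delta\psi)u\quad(u=n,w).\tag{18}$$
By (16), $\phi\cdot Z=nr_w$. So $Y=Z-r_we_4$ is tangent, and $LY=-2(\Delta\psi)\phi$. Thus $2\Delta\psi\in\mathcal D$, and Lemma 4 provides $\partial=\partial_w$. By (18), $\partial u+\psi u\in\mathcal K$.

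The third formula gives
$$\phi_z\cdot\rho_w=(r_w)_z-iw_z,\qquad\phi_z\cdot\rho_n=-in_z.\tag{19}$$
Also $n\,d\rho_w-w\,d\rho_n=-\phi\,d\psi$. Therefore
$$\phi_z\cdot Y_z=n_z\big((r_w)_z-iw_z\big)+iw_zn_z-(r_w)_zn_z=0 .$$
Since $\phi_z\cdot\phi_z$ is constant, Lemma 3 applies to $Y-\partial\phi$. It gives
$$Z-\partial\phi=r_we_4+C\phi.\tag{20}$$

For $u,v\in\mathcal K_0$, (19) and an integration by parts give
$$\int\rho_v\cdot(\rho_u)_z=-2i\int u\,(r_v)_z-\int uv_z .$$
So $\int u(r_v)_z$ is skew in $(u,v)$. As $r_n=0$, it follows that $w\sim r_w$ and $n\sim r_w$. By (20), $W(u,Z-\partial\phi)$ is exact for $u=n,w$.

Finally, for $u=n,w$ we have
$$W(u,Z)=-\rho_u\,d\psi-u\phi*d\psi,\qquad W(\psi u,\phi)=\psi\,d\rho_u-u\phi*d\psi,$$
and $W(\partial u,\phi)+W(u,\partial\phi)=d(\partial\rho_u)$. Hence
$$W(\partial u+\psi u,\phi)=d(\partial\rho_u+\psi\rho_u)+W(u,Z-\partial\phi)$$
is exact. This proves (17). ∎

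### 5.5. The contradiction

The map $w\mapsto\partial_w$ is linear. If $\partial_w=0$, then $\psi_w$ is constant and $W(n,w)=0$, so $w\in\mathbb Rn$ by unique continuation. By Lemma 5, $\dim\mathcal K_0$ is therefore $2$ or $3$.

**Dimension 2.** After rotating $z$, choose $w\in\mathcal K_0$ with $\partial_w=\partial_x$, and put $\psi=\psi_w$. By (17), the vector $\mathbf u=(n,w)$ satisfies $\mathbf u_x=(B-\psi)\mathbf u$ for a constant $2\times2$ matrix $B$. Since $\psi_x=-\det(\mathbf u,\mathbf u_y)$,
$$\psi_{xx}=(\operatorname{tr}B-2\psi)\,\psi_x .$$
So on each line in the $x$-direction, $\psi$ is constant or strictly monotone. Lines on a flat torus are recurrent, so $\psi_x\equiv0$. Then $q_{xx}=2\Delta\psi_x=0$, whence $q_x=0$. This contradicts Lemma 4.

**Dimension 3.** Choose $w_1,w_2$ with $\partial_{w_1}=\partial_x$ and $\partial_{w_2}=\partial_y$, and put $\psi_i=\psi_{w_i}$. Then $2\Delta(\psi_{1,x}+\psi_{2,y})=\Delta q$. So
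$$2(\psi_{1,x}+\psi_{2,y})=q-\bar q,$$
where $\bar q>0$ is the mean of $q$. By (17),
$$\int(n_x+\psi_1n)n_x=\int(n_y+\psi_2n)n_y=0.$$
Adding these and integrating by parts, we obtain
$$\int qn^2=\int|\nabla n|^2=\frac12\int n^2(\psi_{1,x}+\psi_{2,y})=\frac14\int(q-\bar q)n^2 .$$
This is impossible, because $q>0$ and $n\not\equiv0$. Theorem B is proved. ∎

## 6. Proof of Theorem A(2)

By [AR] and Theorem B, it remains to exclude minimizers of genus at least two.

Scale so that $\kappa=4$, and hence $0<\tau<1$. Put
$$R=\pi\tau,\qquad y(v)=\frac{I(\pi v)}{2\pi},\qquad\varrho(v)=\sqrt{y^2+(R-v)^2}\qquad(0\le v\le2R).$$
The function $y$ is strictly concave and symmetric about $R$. A minimizer at $v$ has $y'_+\le H\le y'_-$. Call $(1+H^2)y=aA/8\pi$ its *weight*. We need four facts.

**(a)** The Hopf tori have $y^2=v(2R-v)$. So $\varrho\le R$, with equality exactly when a Hopf torus bounds a minimizer. Its weight is then $R^2/y$.

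**(b)** By (2), a sphere has weight $F\ge2-X^2>2-\frac1{1+H^2}\ge1$.

**(c)** A minimizer of genus $g\ge2$ has weight less than $1$. To see this we use the Hersch–Yang–Yau argument [YY]. There is a nonconstant holomorphic map $\Sigma\to\mathbb S^2$ of degree at most $g$. After a Möbius transformation its components have zero mean, so stability gives $\int q\le8\pi g$. By (1), $aA+|b|\int\nu^2\le8\pi$. Finally $\nu\not\equiv0$, since otherwise $\xi$ would be a nowhere vanishing tangent field.

**(d)** If a minimizer at $v$ has $g\ge1$, then (1) and (4) with $u=1$ give a smooth function $f$ touching $y$ from above at $v$, with $ff''+f'^2+1\le0$ there. The inequality is strict if $g\ge2$. Equivalently, $\varrho^2$ is touched from above by a function whose second derivative at $v$ is nonpositive, and negative if $g\ge2$.

Suppose a minimizer of genus at least two exists at $v_0$. By symmetry we may take $v_0\le R$. Put $m(v)=(1+y'_+(v)^2)\,y(v)$ for $0<v<R$, and $m(R)=y(R)$. A minimizer at $v\le R$ has weight at least $m(v)$. If $v<R$, its weight is at most $m(v-)$. By (c), $m(v_0)<1$. Let
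$$v_*=\inf\{v\in(0,R]:m(v)<1\}\le v_0 .$$

**Step 1: no sphere minimizes on $(v_*,R)$, and $m<1$ there.** On a subinterval of $(0,R)$ without minimizing spheres, $m$ is nonincreasing. Indeed, (d) gives $m'=y'(2yy''+y'^2+1)\le0$ almost everywhere, and the singular part of $dm$ is nonpositive by concavity.

If $v_1<R$ and $m(v_1)<1$, then all minimizers slightly to the right of $v_1$ have weight less than $1$. By (b) they are not spheres. Let $(v_1,v_2)\subset(v_1,R)$ be the maximal interval without spheres. If $v_2<R$, then $m(v_2-)\le m(v_1)<1$, so the interval extends past $v_2$. Hence $v_2=R$, which proves Step 1.

By (d), $\varrho^2$ is concave on $[v_*,R]$. Its left derivative at $R$ is nonnegative, so it is nondecreasing there. This means $yy'_+\ge R-v$, and hence $\varrho^2\le ym<y$ on $(v_*,R)$. Therefore
$$\varrho(v_*)^2\le y(v_*).\tag{21}$$
If $v_*=R$, then $y(R)<1$, and (21) holds strictly. In all cases (21) implies $v_*>0$ and $y(v_*)\le1$.

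**Step 2: $v\le\beta(y(v))$ on $[0,v_*]$, where $\beta(y)=\sqrt y-\sqrt{y-y^2}$.** On $(0,v_*)$ we have $m\ge1$ and $y<1$. So the minimizers there are bounded by spheres or Hopf tori. Note that $r\mapsto r-\sqrt{r^2-y^2}$ is strictly decreasing and equals $\beta(y)$ at $r=\sqrt y$.

Where $\varrho=R$, (a) gives $R^2\ge y$. Hence $v=R-\sqrt{R^2-y^2}\le\beta(y)$.

Where $\varrho<R$, the minimizers are spheres. Put $\sigma=\sqrt{1-y}$ and $p=1/(1+H^2)$. By (b), $y>p(2-p)$. So $1-p>\sigma$, and $H^2>\sigma/(1-\sigma)$. Thus, almost everywhere on this set,
$$\frac{d}{dv}\beta(y)=H\,\frac{(1+2\sigma)\sqrt{1-\sigma}}{2\sigma\sqrt{1+\sigma}}>\frac{1+2\sigma}{2\sqrt{\sigma(1+\sigma)}}>1 .$$
So $v-\beta(y)$ decreases on each component of $\{\varrho<R\}\cap(0,v_*)$. It is nonpositive at the left endpoint of each component. This proves Step 2.

**Step 3.** At $v_*$, (21) gives
$$v_*=(R-\varrho)+\big(\varrho-\sqrt{\varrho^2-y^2}\big)\ge(R-\varrho)+\beta(y),$$
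with equality only if $\varrho^2=y$. Step 2 now forces $\varrho(v_*)=R$ and $y(v_*)=R^2$. In particular (21) is an equality, so $v_*<R$.

Since $\varrho$ is nondecreasing on $[v_*,R]$, symmetric, and at most $R$, we get $\varrho\equiv R$ on $[v_*,2R-v_*]$. Then $m(v_*)=R^2/y(v_*)=1$, so $v_0>v_*$. Thus $\varrho^2$ is constant near $v_0$, which contradicts the strict case of (d). ∎

## 7. The sub-Riemannian limit

The horizontal perimeter of a smooth bounded set $\Omega\subset\mathbb E(\kappa,1)$ is $P(\Omega)=\int_{\partial\Omega}\sqrt{1-\nu^2}$.

**Corollary C.** *For $0<V\le|\mathbb E(\kappa,1)|/2$ with $V$ finite,*
$$\inf_{|\Omega|=V}P(\Omega)=\frac{8\pi^2}{(4H^2+\kappa)^{3/2}},\qquad\text{where}\qquad V=\int_H^\infty\frac{48\pi^2\,dh}{(4h^2+\kappa)^{5/2}} .$$

These are the perimeter and volume of the Pansu spheres of Hurtado and Rosales [HR]. For $\kappa=0$ this is the inequality conjectured by Pansu and recently proved by Chen, Kao and Lien [CKL]. The cases $\kappa\ne0$ are new. We do not characterize equality.

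*Proof.* Stretching the fibers by the factor $\tau$ turns $\mathbb E(\kappa,1)$ into $\mathbb E(\kappa,\tau)$. It multiplies volumes by $\tau$, and $\partial\Omega$ acquires area $\tau\int\sqrt{1-\nu^2+\tau^{-2}\nu^2}$. This integral decreases to $P(\Omega)$ as $\tau\to\infty$. Exchanging two infima gives
$$\inf_{|\Omega|=V}P(\Omega)=\lim_{\tau\to\infty}\tau^{-1}I_\tau(\tau V),$$
where $I_\tau$ is the profile of $\mathbb E(\kappa,\tau)$.

For large $\tau$, §4 gives $I_\tau(\mathcal V(H))=\mathcal A(H)$. By (2) and (5), $\mathcal A/\tau\to8\pi^2a^{-3/2}$ and $k\to3$. Since $\mathcal V=\int_H^\infty 2k\mathcal A\,a^{-1}dh$, dominated convergence gives $\mathcal V/\tau\to48\pi^2\int_H^\infty a^{-5/2}dh$. Both limits are locally uniform and strictly decreasing in $H$, and the result follows. ∎
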